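\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{cor}{Corollary}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title{A Priori Energy Bounds and ALE Structure for Critical Metrics in Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the local $L^2$ norm of the curvature of a noncollapsed anti-self-dual or K\"ahler metric of constant scalar curvature by Betti numbers and volume. We deduce that a complete scalar flat four-manifold of either kind, of finite topological type and with a Sobolev inequality, is ALE of order $2$ if and only if it is conformally parabolic. No integral or pointwise bound on the curvature tensor is assumed. We also obtain an interior curvature estimate and a result on point singularities.
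\end{abstract}

Let $(M,g)$ be a connected oriented Riemannian four-manifold. We write $Rm$, $Rc$, $E$, $R$ and $W^\pm$ for the curvature tensor, the Ricci tensor, its traceless part, the scalar curvature and the two halves of the Weyl tensor. The \emph{energy} of a set is the integral of $|Rm|^2$ over it. The Sobolev constant $C_s$ is the best constant in $\|f\|_{L^4}\le C_s\|\nabla f\|_{L^2}$ for compactly supported $f$.

\begin{defn}
The metric is \emph{critical} if $\Delta Rc=Rm*Rc$, where $*$ is a contraction with fixed coefficients. It is \emph{$v$-noncollapsed} on an open set if $\Vol B(x,s)\ge vs^4$ for every ball with compact closure in that set. The manifold is \emph{conformally parabolic} if for every compact set and every $\epsilon>0$ there is a compactly supported Lipschitz function $0\le f\le1$, equal to $1$ on that set, with $\int|\nabla f|^4dV<\epsilon$. A complete metric is \emph{ALE of order $2$} if each end has coordinates in $(\R^4\setminus B)/\Gamma$ with $\partial^k(g_{ij}-\delta_{ij})=O(|x|^{-2-k})$.
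\end{defn}

Anti-self-dual ($W^+=0$), K\"ahler and Bach-flat metrics of constant scalar curvature are critical, and so are metrics with harmonic curvature. A bound on $C_s$ implies noncollapsing. K\"ahler surfaces carry the complex orientation, so that $|W^+|^2=R^2/24$.

Bando--Kasue--Nakajima \cite{BKN} showed that Ricci-flat manifolds with Euclidean volume growth and finite energy are ALE. Tian--Viaclovsky \cite{TV1,TV2,TV3} extended this to scalar flat critical metrics with $C_s<\infty$; see also \cite{An,CW}. S.~Chen \cite{Ch} obtained the sharp order $2$ in the anti-self-dual and K\"ahler cases. All these results assume finite energy.

On a closed anti-self-dual or K\"ahler manifold, the Gauss--Bonnet and signature formulas compute the energy. This is how it is bounded in compactness theorems such as \cite{TV3,ZZ}. On a ball or an open manifold the formulas have boundary terms, which are a priori as hard to control as the energy. For Einstein metrics, Cheeger--Naber \cite{CN} removed the energy assumption, using a structure theory that depends on a pointwise Ricci bound. We remove it for anti-self-dual and K\"ahler metrics, where no Ricci bound is available.

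For a four-manifold $N$, let $b^-(N)$ be the largest dimension of a negative definite subspace of $H_2(N;\R)$. For $\Omega\subset M$ open, let $\beta(\Omega)$ be the least value of $b_1(N)+b^-(N)$ among oriented four-manifolds $N$ in which $\Omega$ embeds smoothly, preserving orientation. Thus $\beta(\Omega)\le b_1(M)+b_2(M)$, and $\beta(\Omega)=0$ if $\Omega$ is diffeomorphic to an open subset of $\R^4$.

\begin{thm}\label{t:local}
Let $A\subset M$ be compact, and suppose that its open $r$-neighborhood $A_r$ has compact closure. If $g$ is critical and $v$-noncollapsed on $A_r\setminus A$, then
$$\int_A|Rm|^2\le C(v)\left(\int_{A_r}(|W^+|^2+R^2)+\beta(A_r)+\frac{\Vol(A_r\setminus A)}{r^4}\right).$$
\end{thm}

For anti-self-dual and K\"ahler metrics the first term on the right involves only $R$. The only upper volume bound that enters is that of the single shell $A_r\setminus A$.

The next result characterizes ALE spaces by a conformally invariant condition. Finite topological type means that $M$ is the interior of a compact manifold with boundary.

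\begin{thm}\label{t:ALE}
Let $(M,g)$ be complete, noncompact and of finite topological type.

(a) Suppose that $g$ is $v$-noncollapsed, critical outside a compact set, and $W^+,R\in L^2$. If $M$ is conformally parabolic, then its energy is finite.

(b) Suppose that $g$ is anti-self-dual or K\"ahler, $R=0$ outside a compact set, and $C_s<\infty$. Then the following are equivalent:
\begin{itemize}
\item[(i)] $(M,g)$ is ALE of order $2$;
\item[(ii)] $\liminf_{r\to\infty}r^{-4}\Vol B(o,r)<\infty$ for some point $o$;
\item[(iii)] $(M,g)$ is conformally parabolic;
\item[(iv)] the energy is finite.
\end{itemize}
\end{thm}

The implication (iv)$\Rightarrow$(i) is \cite[Theorem 2]{Ch}; the new part is (iii)$\Rightarrow$(iv). In the K\"ahler case with $R\equiv0$, it follows from \cite{HRS} that such a surface is a resolution of a deformation of a quotient singularity.

We outline the proofs. Let $w$ be a $1$-Lipschitz curvature radius. Then $w^{-2}g$ has bounded geometry, and we prove a linear isoperimetric inequality for it, valid apart from long necks (Proposition~\ref{p:iso}). There are two steps. First, a Laplacian comparison for $w$ bounds the $w^{-2}g$-volume of a region, with its necks removed, by its energy and the size of its boundary. The comparison loses a little at every scale. We show that the loss does not accumulate along a neck, because the flux through a neck can increase only when it is close to $2\pi^2/|\Gamma|$. Second, the Gauss--Bonnet and signature formulas bound the energy by $\beta$ and the size of the boundary. Here we need the Cheeger--Gromov estimate of the $\eta$-invariant, which is linear in the volume. The isoperimetric inequality yields Theorem~\ref{t:local} by averaging over boundaries, and Theorem~\ref{t:ALE} because it is incompatible with parabolicity.

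The use of good choppings in the Gauss--Bonnet formula, followed by absorption of the boundary term, is due to Cheeger--Tian \cite{CT}, who treated Einstein metrics. The analysis of almost flat annuli without a Ricci bound goes back to \cite{TV1}. The passage to a graph in the proof of Theorem~\ref{t:ALE} follows Kanai \cite{Ka}.

Known metrics show that the hypotheses are needed.

\begin{prop}\label{p:ex}
There are complete scalar flat K\"ahler surfaces of finite topological type and infinite energy with (a) $C_s<\infty$, or with (b) $\Vol B(o,r)\le Cr^4$ for all $r$.
\end{prop}

The term $\beta$ is needed as well: LeBrun's metrics \cite{Le} on blow-ups of $\mathbb{C}^2$ at $k$ points are asymptotically Euclidean, and their energy tends to infinity with $k$. Theorem~\ref{t:ALE} is special to dimension four, as the Stenzel metric on $T^*S^3$ shows. We do not classify the nonparabolic manifolds with $C_s<\infty$, and for general critical metrics we still assume $W^+\in L^2$.

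We record three consequences.

\begin{cor}\label{c:flat}
A complete, conformally parabolic, scalar flat anti-self-dual metric on $\R^4$ with $C_s<\infty$ is flat.
\end{cor}

\begin{cor}\label{c:int}
Let $g$ be a K\"ahler metric of constant scalar curvature on a domain in $\R^4$, for any complex structure. Suppose that $B(p,2r)$ has compact closure and Sobolev constant at most $C_s$, that $\Vol B(p,2r)\le Vr^4$, and that $|R|\le r^{-2}$. Then
$$\sup_{B(p,r/2)}|Rm|\le C(C_s,V)\,r^{-2}.$$
\end{cor}

There is no smallness assumption here. The local estimates and the Liouville theorem of Chen--Cheng \cite{CC} instead assume integral bounds for the metric and its inverse in holomorphic coordinates.

\begin{cor}\label{c:remov}
Let $g$ be an anti-self-dual or K\"ahler metric of constant scalar curvature on a punctured ball in $\R^4$, uniformly equivalent to the Euclidean metric. Then $g$ has finite energy near the puncture.
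\end{cor}

Finite energy is the curvature hypothesis in the removal of point singularities in \cite{TV1,TV2}, so it is automatic for these metrics.

Section~\ref{s:prelim} contains the results that we quote and the definition of $w$. The examples are in Section~\ref{s:ex}. Section~\ref{s:iso} proves the isoperimetric inequality. The theorems are proved in Section~\ref{s:thm}, and the corollaries in Section~\ref{s:cor}.

\section{Preliminaries}\label{s:prelim}

Unless stated otherwise, $C$ and $c$ are positive constants depending only on $v$. We write $\Psi(t)$ for a quantity depending only on $t$ and $v$ which tends to $0$ with $t$. We use four known results.

\medskip
\noindent(A) \emph{If $g$ is critical on a relatively compact ball $B(x,s)$, with $|Rm|\le s^{-2}$ there and $\Vol B(x,s)\ge vs^4$, then
$|\nabla^jRm|(x)\le C(v,j)s^{-2-j}\|Rm\|_{L^2(B(x,s))}$.}

This is the $\epsilon$-regularity theorem \cite[Theorem 1.2]{TV3}, applied on a ball of radius $c(v)s$, where the energy is below the threshold.

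\medskip
\noindent(B) \cite{CG2} \emph{Let $X$ be complete with $|\sec|\le1$, let $S\subset X$ and $0<t\le1$, and let $T$ be the $t$-neighborhood of $S$. There is a smooth domain $U$ with $S\subset U\subset T$, $\Vol(\partial U)\le Ct^{-1}\Vol(T\setminus S)$ and $|II_{\partial U}|\le Ct^{-1}$.}

\medskip
\noindent(C) \cite{CG1} \emph{If $\Sigma$ is a closed oriented three-manifold with $|\sec|\le1$ and injectivity radius at least $1$, then the $\eta$-invariant of its signature operator satisfies $|\eta(\Sigma)|\le C\,\Vol(\Sigma)$.}

\medskip
\noindent(D) \cite{APS,EGH} \emph{For a compact oriented four-manifold $U$ with boundary $\Sigma$,}
\begin{align}
8\pi^2\chi(U)&=\int_U\Big(|W^+|^2+|W^-|^2-\tfrac12|E|^2+\tfrac1{24}R^2\Big)+\int_\Sigma P_1,\label{e:GB}\\
12\pi^2\tau(U)&=\int_U\big(|W^+|^2-|W^-|^2\big)+\int_\Sigma P_2-12\pi^2\eta(\Sigma),\label{e:sig}
\end{align}
\emph{where $\tau$ is the signature and $|P_i|\le C(|II|^3+|II||Rm|)$.}

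\medskip
We now define the curvature radius. Let $\sigma<1/100$ be a constant, to be fixed in Lemma~\ref{l:vol} in terms of $v$. Put
$$\kappa_0(y)=\min_{0\le j\le6}\big(\sigma/|\nabla^jRm|(y)\big)^{1/(2+j)}\in(0,\infty].$$
We work in one of two settings. In both, $g$ is $v$-noncollapsed on the open set $X$.
\begin{itemize}
\item[(I)] $X=A_r\setminus A$ and $\kappa=\min\{\kappa_0,\theta\delta\}$. Here $\rho=d(\cdot,A)$, $\delta=\min\{\rho,r-\rho\}$ and $0<\theta<1/100$.
\item[(II)] $X=M$ is complete, and $\kappa=\kappa_0$ except at one point $o$, where $\kappa(o)=\min\{\kappa_0(o),1\}$.
\end{itemize}
Define
$$w(x)=\min_{y\in X}\big(\kappa(y)+d(x,y)\big),\qquad Z=\{x\in X:w(x)=\kappa(x)\}.$$
The minimum is attained, $w$ is positive and $1$-Lipschitz, and $B(x,2w(x))$ is relatively compact in $X$. The set $Z$ is closed in $X$, and
\begin{gather}
|\nabla^jRm|\le\sigma w^{-2-j}\quad(0\le j\le6),\label{e:w1}\\
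\text{for each $x$ there is $z\in Z$ with }w(x)=w(z)+d(x,z).\label{e:w2}
\end{gather}
Along a minimal geodesic from $z$ to $x$ the function $w$ grows at unit rate. In particular $|\nabla w|=1$ almost everywhere off $Z$.

Let $d_w$ be the length metric of $w^{-2}g$, and let $d\mu=w^{-4}dV$. We write $\cB(x,t)$ for $d_w$-balls and $N_t(S)$ for open $d_w$-neighborhoods. The metric $d_w$ is complete, $\log w$ is $1$-Lipschitz for it, and
$$B(x,w(x)/2)\subset\cB(x,1),\qquad\cB(x,t)\subset B(x,e^tw(x)).$$
Noncollapsing, (\ref{e:w1}) and Bishop's inequality give
\begin{equation}\label{e:mu}
c(v,t)\le\mu(\cB(x,t))\le C(v,t).
\end{equation}
For the upper bound with $t$ large, cover successively by small balls. Taking a maximal $2$-separated subset of $S$, we get the following consequence for any measure $\lambda$:
\begin{equation}\label{e:cov}
\lambda(\cB(y,1))\ge\epsilon\ \text{ for all }y\in S\quad\Longrightarrow\quad\mu(N_t(S))\le C(v,t)\,\epsilon^{-1}\lambda(N_1(S)).
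\end{equation}

Call $z\in Z$ \emph{ordinary} if $w(z)=\kappa_0(z)$ and $g$ is critical on $B(z,w(z)/2)$. Let $Z^*$ be the set of the other points of $Z$. At an ordinary point equality holds in (\ref{e:w1}) for some $j$, so (A) gives
\begin{equation}\label{e:quantum}
\int_{\cB(z,1)}|Rm|^2\ge c\sigma^2 .
\end{equation}

Finally, we smooth $w$. Let $\zeta$ be a smooth radial probability density on $\R^4$ supported in $|\xi|<10^{-3}$. For $w(y)/2\le t\le2w(y)$ put
$$f(y,t)=\int_{T_yM}\big(w^2(\exp_yt\xi)-t^2|\xi|^2\big)\zeta(\xi)\,d\xi .$$
Since $w$ is $1$-Lipschitz, $|f-w^2|\le w^2/100$ and $|\partial_tf|\le w/100$. So $f(y,t)=t^2$ has a unique solution $t=\hat w(y)$ in this range.

Lift to normal coordinates at a point and rescale so that $w=1$ there. Then $f$ is the integral of $w^2$ against a smooth kernel, minus a constant multiple of $t^2$. By (\ref{e:w1}), this kernel is $\Psi(\sigma)$-close in $C^3$ to the Euclidean one. Hence $\hat w$ is smooth and $|\nabla^j\hat w|\le Cw^{1-j}$ for $j\le2$. It follows that $\hat g=\hat w^{-2}g$ is complete with bounded curvature. By (\ref{e:mu}) and \cite{CGT}, its injectivity radius is at least $c$. Note that if $w=|x-p|$ in Euclidean space, then $\hat w=w$.

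\section{Scalar flat K\"ahler surfaces of infinite energy}\label{s:ex}

\begin{proof}[Proof of Proposition~\ref{p:ex}]
(a) The product $S^2\times H^2$ of surfaces of curvature $1$ and $-1$ is scalar flat, K\"ahler and conformal to $S^4\setminus S^1$. The Yamabe inequality of the round sphere gives $C_s<\infty$. The volume is infinite and $|Rm|$ is a nonzero constant.

(b) Let $(x,\vartheta)$ be polar coordinates on the first factor of $\R^2\times\R^2$, and $(y,z)$ linear coordinates on the second. Put
$$g=(1+x^2)(dx^2+dy^2+dz^2)+\frac{x^2}{1+x^2}(d\vartheta+2y\,dz)^2 .$$
This is the half-plane instanton studied by Weber \cite{We}. It is the momentum construction \cite{HS} over the flat plane, with moment map $t=x^2/2$, base factor $Q=1+2t$ and profile $\phi=2t/Q$. It is complete and K\"ahler, and it is scalar flat because $(Q\phi)''=0$.

The volume density is $x(1+x^2)$, and $B(0,r)\subset\{x\le C\sqrt r,\ y^2+z^2\le r^2\}$. So the volume growth is at most quartic. The totally geodesic surface $y=z=0$ is not flat, and translations in $z$ are isometries. Hence the energy is infinite.
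\end{proof}

\section{An isoperimetric inequality}\label{s:iso}

Put $b_0=\log(1/\sigma)$ and $a=9\sigma$. Suppose that $d_w(x,Z)>b_0$, and let $z$ be as in (\ref{e:w2}). The geodesic from $z$ to $x$ has $d_w$-length $\log(w(x)/w(z))$, so $w(z)<\sigma w(x)$. At distance $t$ from $z$ along it, the sectional curvatures are at least $-\sigma t^{-2}$. Riccati comparison bounds the Hessian of $d(z,\cdot)$ in the orthogonal directions by $(1+\sigma)/t$. Since $w(z)+d(z,\cdot)$ touches $w$ from above at $x$, we obtain
\begin{equation}\label{e:hess}
\nabla^2(w^2/2)\le(1+3\sigma)g,\qquad w\Delta w\le3+a
\end{equation}
in the barrier sense, and hence as distributions. Therefore
$$\nu=a\mu-\mathrm{div}(w^{-3}\nabla w)=w^{-4}(3+a-w\Delta w)$$
is a nonnegative measure on $\{d_w(\cdot,Z)>b_0\}$. For Lipschitz functions $\varphi$ with compact support in this set,
\begin{equation}\label{e:flux}
\int\varphi\,d\nu=a\int\varphi\,d\mu+\int w\langle\nabla\varphi,\nabla w\rangle\,d\mu .
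\end{equation}
We call $y$ \emph{$\epsilon$-conical} if $d_w(y,Z)>b_0+3$ and $\nu(\cB(y,1))\le\epsilon$.

\begin{lemma}\label{l:model}
Let $y$ be $\epsilon$-conical, and rescale so that $w(y)=1$. Lift to the ball $|\xi|<1/10$ in $T_yM$. There is a unit vector $p$ such that $w$ is $\Psi(\epsilon+\sigma)$-close to $|\xi-p|$ in the Lipschitz norm, and $\hat w$ is $\Psi(\epsilon+\sigma)$-close to $|\xi-p|$ in $C^2$.
\end{lemma}

\begin{proof}
Suppose that some point has $k$ preimages under $\exp_y$ in $\{|\xi|<1/7\}$. Lifting paths, every point of $B(y,1/7)$ has at least $k$ preimages in $\{|\xi|<3/7\}$. Noncollapsing gives $k\le C$. So the lift of $\nu$ has mass at most $C\epsilon$ on $\{|\xi|<1/7\}$.

Consider a sequence with $\epsilon,\sigma\to0$. The lifted metrics converge to the Euclidean metric, and a subsequence of the functions $w$ converges uniformly to some $w_\infty$. By (\ref{e:hess}), $\nabla^2(w_\infty^2/2)\le I$ and the gradients converge almost everywhere. Thus $|\nabla w_\infty|=1$. From $\Delta(w^2/2)=4+a-w^4\nu$ we get $\Delta(w_\infty^2/2)=4$. Hence $\nabla^2(w_\infty^2/2)=I$, and $w_\infty=|\xi-p|$ with $|p|=1$.

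When uniformly semiconcave functions converge to a smooth function, their gradients converge locally uniformly. The assertion about $\hat w$ follows from its construction.
\end{proof}

Fix $\epsilon_0=\epsilon_0(v)$ small enough for the next lemma, and assume $\sigma\le\epsilon_0$. Let $G$ be the set of points $x$ such that every point of $\cB(x,100)$ is $\epsilon_0$-conical.

\begin{lemma}\label{l:neck}
Let $x\in G$ and $t=\log w(x)$. Let $P_x$ be the component of $\{|\log w-t|<4\}$ containing $x$. Then $P_x\subset\cB(x,10)$, and $P_x$ is homeomorphic to $\Sigma\times(t-4,t+4)$, with $\log w$ as the projection. Here $\Sigma$ is a closed connected three-manifold whose fundamental group has finite order $m$.

If every point of the cross-section at level $t'$ is $\epsilon$-conical, then the collar $\{|\log w-t'|<1/40\}$ around this cross-section has $\mu$-measure
$$(1\pm\Psi(\epsilon+\sigma))\,\frac1{20}\cdot\frac{2\pi^2}{m}.$$
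\end{lemma}

\begin{proof}
Write $\Psi=\Psi(\epsilon_0)$. By Lemma~\ref{l:model}, on $\cB(x,100)$ we have $\hat w=(1\pm\Psi)w$ and $|\nabla\hat w|=1\pm\Psi$. Moreover, the level set $\{\hat w=s\}$ has principal curvatures $(1\pm\Psi)/s$ there. By the Gauss equation its sectional curvatures are $(1\pm\Psi)/s^2$. Myers' argument shows that its component $\Sigma$ through $x$ is closed, has diameter less than $3.5s$, and has finite fundamental group.

Along the gradient lines of $\hat w$, the function $\log w$ increases at rate $1\pm\Psi$ with respect to $d_w$-arclength. So the lines through $\Sigma$ sweep out an open product region over $(t-5,t+5)$, contained in $\cB(x,10)$. Its part over $[t-4,t+4]$ is compact. This proves the first assertion.

Under the last hypothesis, the same estimates hold with $\Psi(\epsilon+\sigma)$ on the collar $|\log w-t'|<1/20$. By Klingenberg's injectivity radius estimate and volume comparison, the universal cover of a level set $\{\hat w=s\}$ in this collar has volume $(1\pm\Psi(\epsilon+\sigma))2\pi^2s^3$. The coarea formula finishes the proof.
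\end{proof}

Let $G'\subset G$. The components of $\bigcup_{x\in G'}P_x$ are called the \emph{necks} of $G'$. Two sets $P_x$ can overlap only in full cross-sections. So each neck $P$ is a product over an interval $(t_-,t_+)$ of values of $\log w$, and the points of $G'\cap P$ lie over $[t_-+4,t_+-4]$. The cross-sections have $d_w$-diameter at most $20$.

The geodesic from $x\in P$ to the point $z$ of (\ref{e:w2}) must leave $P$, and can do so only at level $t_-$. Hence $t_->-\infty$. The part of $P$ over $(t_-,t_-+1)$ will be called its \emph{first block}. It contains no point of $G'$, and it lies within $g$-distance $Cw(x)$ of every $x\in P$. By (\ref{e:mu}), the part of $P$ over any unit interval has $\mu$-measure between $c$ and $C$. In particular, only finitely many necks meet a compact set.

\begin{lemma}\label{l:mono}
Let $F(t)\,dt$ be the push-forward of $\mu|_P$ by $\log w$. Then, for the right-continuous representative of $F$,
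$$F(t_2)\le(1+\Psi(\sigma))F(t_1)\qquad(t_-<t_1<t_2<t_+).$$
The error does not depend on the length of the neck.
\end{lemma}

\begin{proof}
Testing (\ref{e:flux}) with functions of $\log w$ gives $F'=aF-\nu_*$, where $\nu_*$ is the push-forward of $\nu|_P$. In particular $e^{-at}F$ is nonincreasing.

Suppose that $F(t+2)\ge F(t-2)$, and let $Q$ be the part of $P$ over $(t-2,t+2)$. Then $\nu(Q)\le a\mu(Q)\le C\sigma$. So $F$ is constant on $[t-2,t+2]$ up to a factor $1\pm C\sigma$, and every point at level $t$ is $C\sigma$-conical. By Lemma~\ref{l:neck}, both $F(t-2)$ and $F(t+2)$ equal $(1\pm\Psi(\sigma))2\pi^2/m$.

Now consider the finite sequence $F(t_1),F(t_1+4),F(t_1+8),\dots$, stopping at or before $t_2$. If it is decreasing, its last term is at most $F(t_1)$. Otherwise $F(t_1)$ is at least the initial value of the first nondecreasing step, and the last term is at most the final value of the last such step. Both values are $(1\pm\Psi(\sigma))2\pi^2/m$. In either case the last term is at most $(1+\Psi(\sigma))F(t_1)$. The remaining interval costs at most a factor $e^{4a}$.
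\end{proof}

Put $b=b_0+104$. For a relatively compact open set $D\subset M$ with $\partial D\subset X$, define its boundary layer by
$$Y(D)=N_{b+2}(\partial D).$$

\begin{lemma}\label{l:vol}
If $\sigma=\sigma(v)$ is small enough, then every open set $D$ with compact closure in $X$ satisfies
$$\mu(D\setminus G)\le C\mu(D\cap N_b(Z))+C\mu(Y(D)).$$
\end{lemma}

\begin{proof}
The constants in this proof do not depend on $\sigma$. Write
$$H=\mu(D\cap N_b(Z))+\mu(Y(D)),\qquad G'=\{x\in G\cap D:d_w(x,\partial D)>100\}.$$
We use (\ref{e:flux}) with $\varphi=\varphi_1\varphi_2\varphi_3$, where
$$\varphi_1=\min\{1,(d_w(\cdot,Z)-b_0-1)_+\},\qquad\varphi_2=\min\{1,d_w(\cdot,X\setminus D)\}.$$
The function $\varphi_3$ equals $1$ outside the necks of $G'$. On a neck over $(t_-,t_+)$ it is
$$\varphi_3=\max\{0,\ 1-(\log w-t_-),\ 1-(t_+-\log w)\}.$$
Note that $\varphi_1=\varphi_2=1$ on these necks, and that $\varphi=0$ on $G'$.

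The gradients of $\varphi_1$ and $\varphi_2$ contribute at most $CH$ to the last term of (\ref{e:flux}). The gradient of $\varphi_3$ on a neck contributes
$$\int_{t_+-1}^{t_+}F\,dt-\int_{t_-}^{t_-+1}F\,dt .$$
By Lemma~\ref{l:mono}, this is at most $\Psi(\sigma)$ times the measure of the first block. The first blocks are disjoint subsets of $D\setminus G'$. Therefore
\begin{equation}\label{e:one}
\int\varphi\,d\nu\le\Psi(\sigma)\,\mu(D\setminus G')+CH .
\end{equation}

Now let $x\in D\setminus G'$ lie outside $N_b(Z)\cup Y(D)$. Then $x\notin G$, so some $y\in\cB(x,100)$ is not $\epsilon_0$-conical. Since $d_w(y,Z)>b_0+3$, this means that $\nu(\cB(y,1))>\epsilon_0$. On $\cB(y,1)$ we have $\varphi_1=\varphi_2=1$. We also have $\varphi_3=1$ there, because $d_w(y,G)\ge100$ while the necks lie in $N_{10}(G)$. Applying (\ref{e:cov}) to the measure $\varphi\nu$ gives
\begin{equation}\label{e:two}
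\mu(D\setminus G')\le H+C\epsilon_0^{-1}\int\varphi\,d\nu .
\end{equation}
Choose $\sigma$ so that $C\epsilon_0^{-1}\Psi(\sigma)\le1/2$, and combine (\ref{e:one}) and (\ref{e:two}).
\end{proof}

From now on $\sigma$ and $b$ are fixed. They depend only on $v$.

\begin{lemma}\label{l:index}
Let $D\subset M$ be a relatively compact open set with $\partial D\subset X$, and let $Y=Y(D)$. Then
$$\int_D|Rm|^2\le C\left(\int_{D\cup Y}(|W^+|^2+R^2)+\beta(D\cup Y)+\mu(Y)\right).$$
\end{lemma}

\begin{proof}
Apply (B) to $\bar D\cap X$ in $(X,\hat g)$, after a fixed rescaling, and adjoin $D$ to the resulting domain. We get a compact smooth domain $U$ with $D\subset U\subset D\cup Y$. Its boundary $\Sigma$ lies in $Y$, and with respect to $\hat g$ it satisfies $\Vol(\Sigma)\le C\mu(Y)$ and $|II|\le C$.

The induced metric on $\Sigma$ has bounded curvature. Its injectivity radius is at least $c$. Indeed, a geodesic of $\Sigma$ has bounded geodesic curvature in $\hat g$, and so cannot form a short loop. By (C), and by considering the nerve of a cover by convex balls of a fixed radius,
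\begin{equation}\label{e:bdry}
|\eta(\Sigma)|+b_0(\Sigma)+b_1(\Sigma)\le C\mu(Y).
\end{equation}

Embed $D\cup Y$ in a manifold $N$ which realizes $\beta=\beta(D\cup Y)$. Inclusion preserves intersection numbers, so $-\tau(U)\le b^-(N)$. The Mayer--Vietoris sequence gives $b_1(U)\le b_1(N)+b_1(\Sigma)$. Duality gives $b_3(U)=b_1(U,\Sigma)\le b_1(U)+b_0(\Sigma)$. Hence
\begin{equation}\label{e:top}
-\tau(U)\le\beta,\qquad-\chi(U)\le2\beta+C\mu(Y).
\end{equation}

Apply (\ref{e:sig}) to a metric on $U$ which is conformal to $g$ and equals $\hat g$ near $\Sigma$. The interior integral is conformally invariant. By (\ref{e:bdry}) and (\ref{e:top}),
$$\int_U|W^-|^2\le\int_U|W^+|^2+C\beta+C\mu(Y).$$
Next apply (\ref{e:GB}) to $g$. On $\Sigma$ we have $|II_g|\le C/w$ and $|Rm|\le w^{-2}$, so the boundary term is at most $C\mu(Y)$ in absolute value. By (\ref{e:top}),
$$\tfrac12\int_U|E|^2\le\int_U\Big(|W^+|^2+|W^-|^2+\tfrac1{24}R^2\Big)+C\beta+C\mu(Y).$$
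These two estimates control all components of $Rm$.
\end{proof}

\begin{prop}\label{p:iso}
Let $D$ be an open set with compact closure in $X$, and let $Y=Y(D)$. Then
\begin{align*}
\int_D|Rm|^2+\mu(D\setminus G)\le C\Big(&\mu(Y)+\int_{D\cup Y}(|W^+|^2+R^2)\\
&+\beta(D\cup Y)+\mu(D\cap N_b(Z^*))\Big).
\end{align*}
\end{prop}

\begin{proof}
A point of $D\cap N_b(Z)$ outside $Y\cup N_b(Z^*)$ is within distance $b$ of an ordinary point $z$ with $\cB(z,1)\subset D$. By (\ref{e:quantum}) and (\ref{e:cov}), the set of such points has measure at most $C\int_D|Rm|^2$. Now combine Lemmas~\ref{l:vol} and \ref{l:index}.
\end{proof}

\section{Proofs of Theorems~\ref{t:local} and \ref{t:ALE}}\label{s:thm}

\begin{proof}[Proof of Theorem~\ref{t:local}]
If $A=M$, the theorem follows from (\ref{e:GB}) and (\ref{e:sig}). Otherwise we use setting (I). The constants below do not depend on $\theta$, which will be chosen small in terms of $v$. Since $w\le\theta\delta$, the function $\delta$ then changes by less than one percent over $d_w$-distance $b+2$. Put
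$$I=\int_{A_r}(|W^+|^2+R^2)+\beta(A_r),\qquad V=\Vol(X),$$
$$D_s=\{\delta>s\},\qquad Y_s=N_{b+2}(\{\delta=s\}),\qquad m(s)=\mu(D_s\setminus G).$$

We claim that for each $0<s\le r/2$ there is $u\in(s/2,s)$ with
\begin{equation}\label{e:avg}
\mu(Y_u)\le C\theta\,m(s/4).
\end{equation}
For $u$ in this range, a point $x\in Y_u$ lies in $T=\{s/3<\delta<2s\}$ and satisfies $|\delta(x)-u|\le Cw(x)$. By Fubini's theorem,
$$\int_{s/2}^s\mu(Y_u)\,du\le C\int_Tw\,d\mu .$$
On $T$ we have $w\le2\theta s$. So $T\setminus G$ contributes at most $2\theta s\,m(s/4)$ to the last integral.

Let $P$ be a neck of $G$ which meets $T$. Summing a geometric series over unit intervals of $\log w$ gives $\int_{P\cap T}w\,d\mu\le C\theta s$. The first block of $P$ lies within distance $C\theta s$ of $T$. It is therefore contained in $D_{s/4}\setminus G$, and it has measure at least $c$. So there are at most $Cm(s/4)$ such necks. This proves (\ref{e:avg}).

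The metric is critical on $X$, so every point of $Z^*$ satisfies $w=\theta\delta$. Hence $w\ge c\theta s$ on $D_u\cap N_b(Z^*)$, and this set has measure at most $C(\theta s)^{-4}V$. Proposition~\ref{p:iso}, applied to $D_u\supset D_s$, now gives
$$m(s)\le CI+C(\theta s)^{-4}V+C\theta\,m(s/4).$$

Let $m^*=\sup_{0<s\le r/2}s^4m(s)$. The metric is smooth on the compact set $\overline{A_r}$, so $w/\delta$ has a positive lower bound, depending on $g$. Thus $m^*<\infty$, and
$$m^*\le Cr^4I+C\theta^{-4}V+4^4C\theta\,m^* .$$
Fix $\theta$ so that the last coefficient is at most $1/2$. Then $m^*\le C(r^4I+V)$.

By (\ref{e:avg}) with $s=r/4$, there is $u\in(r/8,r/4)$ with $\mu(Y_u)\le C(I+r^{-4}V)$. The open set $A_u$ contains $A$, and its boundary lies in $\{\delta=u\}$. Lemma~\ref{l:index} with $D=A_u$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ALE}]
(a) We use setting (II). Let $K$ be a compact set outside which $g$ is critical. A point $z\in Z^*\setminus\{o\}$ satisfies
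$$d(z,K)\le w(z)/2\le(1+d(z,o))/2 .$$
So $Z^*$ is bounded, and $N_b(Z^*)$ has finite measure. Let $C_0$ denote constants which may depend on $(M,g)$. By Proposition~\ref{p:iso},
\begin{equation}\label{e:global}
\int_D|Rm|^2+\mu(D\setminus G)\le C_0+C\mu(Y(D))
\end{equation}
for every relatively compact open set $D$.

Fix an end $\cE\cong S\times(0,\infty)$, with $S$ closed and connected. We must show that $\cE$ has finite energy. Since $H_3(\cE;\mathbb{Z}_2)=\mathbb{Z}_2$, a cross-section in $\cE$ of a neck of $G$ either bounds a compact region in $\cE$, or separates $S\times\{0\}$ from infinity.

\medskip
Case 1. Cross-sections of the second kind occur arbitrarily far out in $\cE$.

The regions between $S\times\{0\}$ and these cross-sections exhaust $\cE$. The cross-sections have $d_w$-diameter at most $20$, so by (\ref{e:mu}) the boundary layers of the regions have bounded measure. Then (\ref{e:global}) shows that $\cE$ has finite energy.

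\medskip
Case 2. They do not. We show that this contradicts parabolicity.

No neck is unbounded in $\cE$, since such a neck would be a neighborhood of the end and Case 1 would hold. Only finitely many necks meet a compact set. So, with finitely many exceptions, a neck $P$ meeting $\cE$ lies in $\cE$ and its cross-sections bound compact regions in $\cE$. Let $K_P$ be the larger of the two regions bounded by the cross-sections at levels $t_-+1$ and $t_+-1$. It contains $\cB(x,1)$ for every $x\in G\cap P$.

The regions $K_P$ have disjoint connected boundaries, so any two are nested or disjoint. Each is contained in only finitely many others, because their boundaries must cross a fixed path from it to $S\times\{0\}$. Thus the maximal regions form a disjoint, locally finite family of compact sets. Let $M_0$ be the complement in $\bar\cE$ of their interiors. Then $M_0$ is unbounded. Outside a compact set, its points have $d_w$-distance at least $1$ from $G$.

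Let $\mathcal V$ be a maximal $1$-separated subset of $M_0$. Join two of its points by an edge if their $d_w$-distance is at most $30$. This gives an infinite graph of bounded degree. For a finite set $\mathcal F\subset\mathcal V$, let $e(\mathcal F)$ be the number of edges leaving $\mathcal F$. Take the union of the closed $d_w$-balls of radius $2$ about the points of $\mathcal F$, together with all maximal regions which meet these balls. Let $D$ be the interior of this compact set.

Suppose that $y\in\partial D\cap\cE$. Then $y$ is within distance $22$ of $\mathcal F$. The maximal regions which were not included are disjoint from $\bar D$. So $y$ is a limit of points of $M_0$ at distance more than $2$ from $\mathcal F$, and each such point is within distance $1$ of $\mathcal V\setminus\mathcal F$. Hence $y$ is within distance $22$ of an endpoint of an edge leaving $\mathcal F$. The rest of $\partial D$ lies in a fixed compact set. By (\ref{e:mu}),
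$$\mu(Y(D))\le C_0+Ce(\mathcal F).$$
On the other hand, the balls $\cB(x,1/2)$ with $x\in\mathcal F$ are disjoint and lie in $D$. They miss $G$, except when $x$ belongs to a fixed finite set. So (\ref{e:global}) gives
$$|\mathcal F|\le C_0+Ce(\mathcal F).$$

Let $h:\mathcal V\to[0,1]$ have finite support. Apply the last inequality to the sets $\{h^4>t\}$ and integrate over $t\in(0,1)$. By Young's inequality,
\begin{align*}
\sum_xh(x)^4&\le C_0+C\sum_{x\sim y}|h(x)^4-h(y)^4|\\
&\le C_0+\tfrac12\sum_xh(x)^4+C\sum_{x\sim y}|h(x)-h(y)|^4 .
\end{align*}
Let $f$ be a cutoff function as in the definition of parabolicity, and let $h(x)$ be its $\mu$-average over $\cB(x,1)$. The metric $\hat g$ has bounded geometry, and $\int|\nabla f|^4dV$ is conformally invariant. So the local Poincar\'e inequality bounds the last sum by $C\int|\nabla f|^4dV$. We conclude that
$$\sum_xh(x)^4\le C_0+C\int|\nabla f|^4dV .$$
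By parabolicity we can have $h=1$ at arbitrarily many vertices while the integral is at most $1$. This is a contradiction. There are finitely many ends, so (a) is proved.

\medskip
(b) Clearly (i) implies (ii). Assume (ii). Choose radii with $r_{i+1}>2r_i$ and $\Vol B(o,r_i)\le Vr_i^4$. Let $f_i$ be the radial cutoff which decreases linearly from $1$ to $0$ between $r_i/2$ and $r_i$. These functions have gradients with disjoint supports. So the average of $k$ of them satisfies $\int|\nabla f|^4dV\le16Vk^{-3}$, which gives (iii).

Under the hypotheses of (b), the metric is noncollapsed and critical outside a compact set, and $W^+$ and $R$ have compact support. So (iii) implies (iv) by part (a). Finally, \cite[Theorem 2]{Ch} states that a complete noncompact K\"ahler or anti-self-dual four-manifold with $R=0$ outside a compact set, $C_s<\infty$ and finite energy is ALE of order $2$. Hence (iv) implies (i).
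\end{proof}

\section{Proofs of Corollaries~\ref{c:flat}, \ref{c:int} and \ref{c:remov}}\label{s:cor}

\begin{proof}[Proof of Corollary~\ref{c:flat}]
By Theorem~\ref{t:ALE} the metric is ALE. The group $\Gamma$ is trivial, since $\R^4$ is simply connected at infinity. Apply (\ref{e:GB}) and (\ref{e:sig}) to the regions bounded by large coordinate spheres. These regions have $\chi=1$ and $\tau=0$, and the boundary terms converge to those of a Euclidean ball. So (\ref{e:sig}) gives $W^-=0$, and then (\ref{e:GB}) gives $E=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:int}]
Rescale so that $r=1$. Theorem~\ref{t:local}, with $A=\overline{B(p,1)}$ and $\beta=0$, bounds the energy of $B(p,1)$ in terms of $C_s$ and $V$.

Suppose that the estimate fails along a sequence. Rescale each metric so that $|Rm|=1$ at a maximum point of $(1-d(p,\cdot))^2|Rm|$. By (A) and noncollapsing, a subsequence converges smoothly to a complete nonflat scalar flat K\"ahler surface $M_\infty$. The limit has finite energy and satisfies the Sobolev inequality, so it is ALE of order $2$ by \cite{Ch}. Every compact subset of $M_\infty$ embeds smoothly in $\R^4$.

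The intersection form of $M_\infty$ is therefore zero. It is also nondegenerate, because the ends are modeled on rational homology spheres. So $b_2(M_\infty)=0$, and $H^2_c(M_\infty;\R)=0$.

The Ricci form $\varrho$ is closed, anti-self-dual and $O(|x|^{-4})$. Integrating from infinity and using $H_c^2=0$, we can write $\varrho=d\alpha$ with $\alpha=O(|x|^{-3})$. Stokes' theorem gives $\int\varrho\wedge\varrho=0$, so $\varrho=0$.

Ricci-flat K\"ahler ALE surfaces are classified \cite{Kr,Su}. A nonflat simply connected one has $b_2>0$. One that is not simply connected has a nontrivial cyclic group at infinity. Thus a lens space with nontrivial fundamental group embeds in $\R^4$. This contradicts Hantzsche's theorem \cite{Ha} that the torsion of $H_1$ of a closed three-manifold in $\R^4$ has the form $T\oplus T$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:remov}]
Regard the ball as a subset of $S^4$. Extend $g$ from a smaller punctured ball to a smooth metric on $M=S^4\setminus\{0\}$. Then $\beta(M)=0$ and $\int_M(|W^+|^2+R^2)<\infty$.

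Let $A$ be the complement of the open Euclidean ball of radius $t$, and let $r=ct$, with $c$ small in terms of the equivalence constant. For small $t$, the shell $A_r\setminus A$ lies in $\{t/2<|x|<t\}$. There the metric is critical and uniformly noncollapsed, and the shell has volume at most a fixed multiple of $r^4$. Theorem~\ref{t:local} bounds the energy of $A$ independently of $t$. Let $t\to0$.
\end{proof}

\end{document}
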